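\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[The range of the Cuntz semigroup]{\textbf{The range of the Cuntz semigroup for simple C$^*$-algebras of stable rank one}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\W}{\mathrm{W}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

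\begin{abstract}
We determine the ordered monoids that occur as Cuntz semigroups of separable, simple C$^*$-algebras of stable rank one. Outside the elementary case, they are exactly the monoids obtained by completing a countable simple Riesz group, which may be perforated, and adjoining compact elements from a countable abelian group. We also characterize them by a short list of axioms. No form of strict comparison is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

The Cuntz semigroup $\W(A)$ of a C$^*$-algebra $A$, defined in \cite{cu}, records how the positive elements in matrices over $A$ compare. It separates simple nuclear algebras that have the same K-theory and traces (\cite{toms}). Its stabilized version $\Cu(A)=\W(A\otimes\mathcal K)$ belongs to a category of ordered monoids introduced by Coward, Elliott and Ivanescu (\cite{cei}). Antoine, Bosa and Perera showed in \cite{abp} that $\Cu(A)$ is a completion of $\W(A)$ when $A$ has stable rank one. With an abstract setting in place, one wants to know which of its objects come from C$^*$-algebras. This is the range problem for the Cuntz semigroup (see \cite[Chapter 9]{apt}).

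For simple algebras, the answer is known under regularity assumptions. If $A$ is simple, separable, unital, exact, finite and $\mathcal Z$-stable, then
\begin{equation}\label{eq:regular}
\Cu(A)\cong \V(A)\sqcup\mathrm{LAff}(\mathrm{T}(A))^{++}
\end{equation}
(\cite{bpt}, \cite{bt}, \cite{abp}), and the problem reduces to the range of the Elliott invariant (\cite{ell}). The formula fails for the algebras of stable rank one built in \cite{vil} and \cite{toms}, where traces do not determine the order. Antoine, Perera, Robert and Thiel proved in \cite{aprt} that stable rank one still forces Riesz interpolation in $\Cu(A)$. More recently, Cano and Toms found a copy of $\mathrm{LAff}(\mathrm{T}(A))^{++}$ inside the Cuntz semigroup of certain Villadsen algebras (\cite{ct}). To our knowledge, no substitute for \eqref{eq:regular}, and no description of the range, has been available without strict comparison.

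In this paper we provide both. The affine functions in \eqref{eq:regular} have to be replaced by the monoid $\Lambda(G)$ of open intervals in a simple Riesz group $G$. Given a group homomorphism $\rho\colon K\to G$, put $K^{++}=\{k\in K\mid\rho(k)>0\}$. In Section~\ref{sec:completion} we make
\[
S(G,K,\rho)=\{0\}\sqcup K^{++}\sqcup\Lambda(G)
\]
into an ordered monoid. Our main result is the following; the axioms in (ii) are stated in Section~\ref{sec:prelim}.

\begin{theorem*}
For a partially ordered monoid $S$, the following conditions are equivalent:
\begin{enumerate}[{\rm (i)}]
\item $S\cong\Cu(A)$ for a separable, simple, non-elementary C$^*$-algebra $A$ of stable rank one.
\item $S$ is a countably based, simple, non-elementary $\Cu$-semigroup that satisfies {\rm (O5)}, {\rm (O6)}, weak cancellation and Riesz interpolation, and in which thin elements are dense.
\item $S\cong S(G,K,\rho)$ for a countable simple Riesz group $G$, a countable abelian group $K$ and a homomorphism $\rho\colon K\to G$.
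\end{enumerate}
\end{theorem*}

Thin elements were introduced by Thiel and Vilalta in \cite{tv}, where they are related to covering dimension zero and to algebraic $\Cu$-semigroups. Our passage from (ii) to (iii) is close in spirit to that work. In Section~\ref{sec:structure} we show that thin elements are dense for every algebra as in (i). The closest earlier result is Fu's theorem on tracial oscillation (\cite{fu}), in which smallness is measured by quasitraces and not by the Cuntz order.

Most of the work lies in (iii) $\Rightarrow$ (i). As in Bergman's realization of monoids by rings (\cite{ber}), we impose relations one at a time by universal constructions. There are two difficulties. Every new positive element must be given a value in $G$, and the perforation of $G$ rules out the usual Hahn--Banach argument. This is dealt with in Section~\ref{sec:extension} by repeated halving. Moreover, the constructions must create neither unwanted Cuntz comparisons nor unwanted projections. We prove this in Section~\ref{sec:amalgams} by a separation argument in amalgamated free products. The algebra is assembled in Section~\ref{sec:existence}. In Section~\ref{sec:applications} we deduce the range of $\W(A)$ and other consequences. The algebras we construct are not claimed to be nuclear.

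\section{Notation and preliminaries}\label{sec:prelim}

A \emph{$\Cu$-semigroup} is a positively ordered abelian monoid $S$ in which increasing sequences have suprema, every element is the supremum of a sequence that increases for the way-below relation $\ll$, and addition is compatible with suprema and with $\ll$. An element $x$ is \emph{compact} if $x\ll x$. We call $S$ \emph{countably based} if it has a countable subset that meets the order interval $[x',x]$ whenever $x'\ll x$. It is \emph{simple} if $x'\ll x$ and $y\neq0$ imply $x'\leq ny$ for some $n$. It is \emph{non-elementary} if it is nonzero and has no minimal nonzero element. We use the following axioms.
\begin{enumerate}
\item[(O5)] If $x'\ll x\leq y$, there is $c$ with $x'+c\leq y\leq x+c$.
\item[(O6)] If $x'\ll x\leq y+z$, there are $e\leq x,y$ and $f\leq x,z$ with $x'\leq e+f$.
\end{enumerate}
\emph{Weak cancellation} means that $x+w\leq y+w'$ and $w'\ll w$ imply $x\leq y$. \emph{Riesz interpolation} means that $x_1,x_2\leq y_1,y_2$ implies $x_1,x_2\leq w\leq y_1,y_2$ for some $w$.

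We write $[a]$ for the Cuntz class of $a$. The semigroup $\Cu(A)$ satisfies (O5) and (O6) (\cite{rw}, \cite{rob}). It is countably based if $A$ is separable, and it is simple exactly when $A$ is. If $A$ has stable rank one, then $\Cu(A)$ has weak cancellation (\cite{rw}) and Riesz interpolation (\cite{aprt}), and its compact elements form the cancellative monoid $\V(A)$ (\cite{cei}). If $A$ is moreover simple, then $\Cu(A)$ is non-elementary exactly when $A$ is.

\begin{definition}
{\rm (cf. \cite{tv})} An element $t$ of a simple $\Cu$-semigroup is \emph{thin} if $t\ll t+z$ for every $z\neq0$. Thin elements are \emph{dense} if, whenever $x'\ll x$, there is a thin $t$ with $x'\leq t\leq x$.
\end{definition}

The next lemma collects standard facts.

\begin{lemma}\label{lem:basic}
Let $S$ be a $\Cu$-semigroup with {\rm (O5)} and weak cancellation.
\begin{enumerate}[{\rm (i)}]
\item If $x$ is not compact and $x'\ll x$, then $x'+z\ll x$ for some $z\neq0$.
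\item If $x$ is compact and $x\leq y$, then $y=x+c$ for some $c$.
\item Summands of compact elements are compact.
\item Suppose also that $S$ is simple and non-elementary, and satisfies {\rm (O6)}. Then any two nonzero elements have a nonzero lower bound, and for $z\neq0$ there is $z'\neq0$ with $2z'\leq z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). Take $x'\ll x_1\ll x_2\ll x$ and $c$ with $x_1+c\leq x\leq x_2+c$. Then $c\neq0$, and any nonzero $z\ll c$ will do.

(ii). This is (O5).

(iii). If $x+y$ is compact, then $x+y\leq x'+y'$ with $x'\ll x$ and $y'\ll y$, so $x\leq x'$.

(iv). The first assertion follows by applying (O6) repeatedly to an inequality $x'\leq ny$, where $0\neq x'\ll x$. For the second, take $0\neq x'\ll x<z$ and $c$ with $x'+c\leq z\leq x+c$. Then $c\neq0$, and we let $z'$ be a nonzero lower bound of $x'$ and $c$.
\end{proof}

By a \emph{simple Riesz group} we mean a partially ordered abelian group $G$ with a strictly positive element, such that:
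\begin{enumerate}[{\rm (i)}]
\item for all $g$ and all $z>0$ there is $n$ with $g<nz$;
\item for nonempty finite families with $g_i<h_j$, there is $w$ with $g_i<w<h_j$.
\end{enumerate}
Thus we exclude $\Z$, and we allow perforation and torsion. The order $\leq$ has Riesz interpolation and decomposition, and for $z>0$ and $n\geq1$ there is $z'>0$ with $nz'<z$. We write $g\preceq h$ if $g<h+z$ for all $z>0$. Note that $g<h\preceq k$ and $g\preceq h<k$ both imply $g<k$.

Fix $u>0$, and let $\Sigma$ be the set of states of $(G,u)$. We need the following facts from \cite[Chapters 4, 7, 10 and 11]{poag}. If $\sigma(g)>0$ for all $\sigma\in\Sigma$, then $ng>u$ for some $n$. The functions $\sigma\mapsto\sigma(g)/2^r$ are dense in $\mathrm{Aff}(\Sigma)$. The set $\Sigma$ is a nonempty Choquet simplex. Hence, by Edwards' theorem, a continuous affine function can be inserted between a continuous convex function on $\Sigma$ and a larger continuous concave one.

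\section{Completions of Riesz groups}\label{sec:completion}

Let $G$ be a countable simple Riesz group. An \emph{open interval} in $G$ is a downward hereditary subset $I$ that contains $0$, and in which any two elements have a strict upper bound. The set $\Lambda(G)$ of open intervals is a semigroup under elementwise addition. For $g>0$, it contains $\hat g=\{h\in G\mid h<g\}$.

\begin{definition}
Let $\rho\colon K\to G$ be a homomorphism of abelian groups. Put $S(G,K,\rho)=\{0\}\sqcup K^{++}\sqcup\Lambda(G)$, where $0$ is the neutral and least element. Addition extends that of $K^{++}$ and $\Lambda(G)$ by $k+I=\widehat{\rho(k)}+I$. For $k,l\in K^{++}$ and $I,J\in\Lambda(G)$, the order is given by:
\begin{enumerate}[{\rm (i)}]
\item $k\leq l$ if $k=l$ or $\rho(k)<\rho(l)$;
\item $I\leq J$ if $I\subseteq J$;
\item $I\leq k$ if $I\subseteq\widehat{\rho(k)}$;
\item $k\leq I$ if $\rho(k)\in I$.
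\end{enumerate}
\end{definition}

If $G$ is a dense subgroup of $\mathrm{Aff}(\Delta)$ with the strict order, for a metrizable Choquet simplex $\Delta$, then $\Lambda(G)\cong\mathrm{LAff}(\Delta)^{++}$ and we recover the monoid in \eqref{eq:regular}.

The following criterion will be used twice. One should think of $\omega\in\cM$ as the assertion that the value $\theta(\omega)$ is attained between $\omega^-$ and $\omega^+$.

\begin{proposition}\label{prop:recognition}
Let $S$ be a $\Cu$-semigroup with {\rm (O5)} and weak cancellation, whose monoid of compact elements is identified with $\{0\}\cup K^{++}$. Let $\cM$ be a monoid with additive maps $\theta\colon\cM\to G$ and $\omega\mapsto\omega^\pm\in S$, where $\omega^-\leq\omega^+$. Assume that:
\begin{enumerate}[{\rm (a)}]
\item If $\omega^+\leq\eta^-$, then $\theta(\omega)\preceq\theta(\eta)$.
\item If $\theta(\omega)<\theta(\eta)$, then $\omega^-\leq\eta^+$.
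\item If $0\neq x'\ll x$, there is $\omega$ with $x'\leq\omega^-$, $\omega^+\leq x$ and $\theta(\omega)>0$.
\item If $0<g<h$, there are $\omega,\eta$ with $g\leq\theta(\omega)$, $\omega^+\ll\eta^-$ and $\theta(\eta)\leq h$.
\item If $k\in K^{++}$, there is $\omega$ with $\omega^-=\omega^+=k$ and $\theta(\omega)=\rho(k)$.
\end{enumerate}
Then $S\cong S(G,K,\rho)$.
\end{proposition}
\begin{proof}
For $x\neq0$, put
\[
\alpha(x)=\{g\in G\mid g<\theta(\omega)\text{ for some $\omega$ with }\omega^+\ll x\}\,.
\]
If $\omega_1^+,\omega_2^+\ll x$, then (c) gives $\eta$ with $\omega_i^+\leq\eta^-$, $\eta^+\ll x$ and $\theta(\eta)>0$. By (a) and interpolation, $\alpha(x)\in\Lambda(G)$. The map $\alpha$ preserves the order and takes suprema of increasing sequences to unions.

Clearly $\alpha(x)+\alpha(y)\subseteq\alpha(x+y)$. If $\omega^+\ll x+y$, then $\omega^+\leq\eta_1^-+\eta_2^-$ with $\eta_1^+\ll x$ and $\eta_2^+\ll y$. Any $g<\theta(\omega)$ then satisfies $g<\theta(\eta_1)+\theta(\eta_2)$, so it lies in $\alpha(x)+\alpha(y)$. Thus $\alpha$ is additive.

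Suppose that $x$ is not compact and $\alpha(x)\subseteq\alpha(y)$. Given $0\neq x'\ll x$, choose $\omega$ with $x'\leq\omega^-$ and $\omega^+\ll x$. By Lemma~\ref{lem:basic}(i) and (c), there is $\eta$ with $\theta(\eta)>0$ and $\omega^++\eta^+\ll x$. Hence $\theta(\omega)\in\alpha(x)\subseteq\alpha(y)$, and (b) gives $x'\leq y$. Therefore $x\leq y$.

Given $I\in\Lambda(G)$, choose a cofinal sequence $0<g_1<g_2<\cdots$ in $I$. Let $\omega_n,\eta_n$ be given by (d) for $g_{2n}<g_{2n+1}$. By (b), $\eta_n^-\leq\omega_{n+1}^+\leq\eta_{n+1}^-$. By (a), $\hat g_{2n}\subseteq\alpha(\eta_n^-)\subseteq\hat g_{2n+1}$. Thus $x=\sup\eta_n^-$ satisfies $\alpha(x)=I$, and $x$ is not compact because $I\not\subseteq\hat g_{2n+1}$. So $\alpha$ is a bijection from the non-compact elements onto $\Lambda(G)$.

Finally, let $k\in K^{++}$. By (a) and (e), $\alpha(k)=\widehat{\rho(k)}$. If $k\leq y$ and $k\neq y$, then $y=k+c$ with $c\neq0$, so $\rho(k)\in\alpha(y)$. Conversely, if $\rho(k)\in\alpha(y)$, then $k\leq y$ by (b), and $k\neq y$. Together with Lemma~\ref{lem:basic}(iii), this shows that the identity on compact elements and $\alpha$ on the others define an isomorphism.
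\end{proof}

\section{The Cuntz semigroup in stable rank one}\label{sec:structure}

A tridiagonal hermitian matrix with nonzero subdiagonal entries has simple eigenvalues. Stable rank one is enough to carry out Householder's reduction to this form.

\begin{lemma}\label{lem:tridiagonal}
Let $B$ be a unital C$^*$-algebra of stable rank one. The self-adjoint elements $h\in M_n(B)$ for which $h^2+e_{11}$ is invertible are dense in $M_n(B)_{sa}$.
\end{lemma}
\begin{proof}
The case $n=1$ is trivial. For $n\geq2$, write $h=\left(\begin{smallmatrix}h_{11}&v^*\\ v&k\end{smallmatrix}\right)$, and perturb the first entry of the column $v$ to an invertible element. Then $v=w|v|$, with $|v|$ invertible and $w$ an isometry. By cancellation of projections, $w$ is the first column of a unitary $U\in M_{n-1}(B)$. After conjugating by $1\oplus U$, we may assume that $v=(|v|,0,\dots,0)^{t}$. By induction, we may perturb $k$ so that $k^2+e_{11}$ is invertible in $M_{n-1}(B)$.

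In a faithful representation, let $(\xi_m,\xi_m')$ be vectors with $\xi_m\to0$ and $h(\xi_m,\xi_m')\to0$. The first row shows that $e_{11}\xi_m'\to0$, and the other rows show that $k\xi_m'\to0$. Thus $\xi_m'\to0$, as required.
\end{proof}

\begin{theorem}\label{thm:thin}
Let $A$ be a separable, simple C$^*$-algebra of stable rank one. Then thin elements are dense in $\Cu(A)$.
\end{theorem}
\begin{proof}
Let $x'\ll x$ and $z\neq0$. We first find $y',y$ with
\begin{equation}\label{eq:almostthin}
x'\leq y'\ll y\leq x\quad\text{and}\quad y\leq y'+z\,.
\end{equation}
Let $B$ be the hereditary subalgebra of $A\otimes\mathcal K$ generated by a representative of $z$. It has stable rank one. By simplicity, there are $n$, $a\in M_n(B)_+$ and $\epsilon>0$ with $x'\leq[(a-2\epsilon)_+]$ and $[a]\leq x$. Lemma~\ref{lem:tridiagonal} gives a self-adjoint $h\in M_n(\tilde B)$ and $0<\delta<\epsilon/2$ with
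\[
\|h-a\|<\epsilon/2\quad\text{and}\quad(h-\epsilon)^2+e_{11}\geq2\delta^2\,.
\]
The elements $(h-\epsilon)_+$ and $(h-\epsilon+\delta)_+$ lie in $M_n(B)$. Let $y'$ and $y$ be their classes, so that $x'\leq y'\ll y\leq x$. Let $f\geq0$ be a continuous function that is nonzero exactly on $(\epsilon-\delta,\epsilon+\delta)$. Then $f(h)\in M_n(B)$ and $y\leq y'+[f(h)]$. Since $f(h)e_{11}f(h)\geq\delta^2f(h)^2$, we get $f(h)\precsim e_{11}f(h)^2e_{11}\in B$. Hence $[f(h)]\leq z$, which proves \eqref{eq:almostthin}.

Now let $(z_m)$ list the nonzero elements of a countable basis. Applying \eqref{eq:almostthin} repeatedly, we obtain $x'\leq y_1'\leq y_2'\leq\cdots$ and $x\geq y_1\gg y_2\gg\cdots$, with $y_m'\ll y_m\leq y_m'+z_m$. Put $t=\sup y_m'$. Then $x'\leq t\leq x$, and $t\leq y_{m+1}\ll y_m\leq t+z_m$ for every $m$. So $t$ is thin.
\end{proof}

\begin{theorem}\label{thm:structure}
Let $S$ be a countably based, simple, non-elementary $\Cu$-semigroup with {\rm (O5)}, {\rm (O6)}, weak cancellation and Riesz interpolation, in which thin elements are dense. Then $S\cong S(G,K,\rho)$ for some $G$, $K$ and $\rho$, with $G$ and $K$ countable.
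\end{theorem}
\begin{proof}
We use Lemma~\ref{lem:basic}(iv) freely. It shows that the thin elements form a submonoid $T$, which contains the compact elements. Write $x\lhd y$ if $x+z\leq y$ for some $z\neq0$. If $c\in T$ and $x+c\lhd y+c$, then $x\lhd y$. Indeed, $x+z_1+(c+z_2)\leq y+c$ for some nonzero $z_1,z_2$, and $c\ll c+z_2$, so weak cancellation applies.

Let $G_0$ be the Grothendieck group of $T$, and write $\bar a$ for the class of $a\in T$. By the above, we may order $G_0$ by declaring $\bar a-\bar b>0$ if $b\lhd a$. For $a,b\in T$, the inequality $a\leq b$ implies $\bar a\preceq\bar b$. Since $S$ is simple, every strictly positive element of $G_0$ is an order unit. Also, if $g>0$, there is a nonzero $z\in T$ with $2\bar z<g$.

To check interpolation, we may translate and consider $a_i,b_j\in T$ with $a_i\lhd b_j$. Choose a nonzero $z\in T$ with $a_i+4z\leq b_j$ for all $i,j$, and then $w\in S$ with $a_i+4z\leq w\leq b_j$. As $a_i+2z\ll w$, there is $t\in T$ with $a_i+2z\leq t\leq w$ for all $i$. Then $\bar a_i<\bar t-\bar z<\bar b_j$. So $G_0$ is a simple Riesz group.

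Choose a countable basis $T_0$ of $S$ that consists of thin elements. It contains all compact elements. Let $G$ be a countable subgroup of $G_0$ that contains the image of $T_0$ and has strict interpolation. Let $K$ be the Grothendieck group of the compact elements, which form a cancellative monoid, and let $\rho\colon K\to G$ be the natural map. By Lemma~\ref{lem:basic}(ii) and (iii), $K^{++}$ is the set of nonzero compact elements.

We apply Proposition~\ref{prop:recognition} to $\cM=\{t\in T\mid\bar t\in G\}$, with $t^\pm=t$ and $\theta(t)=\bar t$. Only (d) needs proof. Since $t\lhd t'$ implies $t\ll t'$ for thin $t$, it suffices to show that if $0<g<h$ in $G$, then $g<\bar t<h$ for some $t\in T_0$. Choose $a,b,z\in T$, with $z\neq0$, such that $g+2\bar z<\bar a-\bar b<h$. Then $b\ll b+z\leq a$, so (O5) gives $c$ with $b+c\leq a\leq b+z+c$. As $a\ll a+z$, there is $c'\ll c$ with $a\leq b+2z+c'$. Any $t\in T_0$ with $c'\leq t\leq c$ satisfies $\bar a-\bar b-2\bar z\preceq\bar t\preceq\bar a-\bar b$, as desired.
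\end{proof}

\section{Extension of positive maps}\label{sec:extension}

In this section $G$ is a simple Riesz group with state space $\Sigma$. The first lemma rests on a decomposition that goes back to Wehrung (\cite{weh}).

\begin{lemma}\label{lem:division}
Given $y\geq0$ and $z>0$ in $G$, and $n\geq1$, there is $x\geq0$ with $nx\leq y\leq nx+(n-1)z$.
\end{lemma}
\begin{proof}
Write $y$ as a finite sum of elements of $[0,z]$. Given two of them, $a$ and $b$, choose $c$ with $0,\,a+b-z\leq c\leq a,b$, and replace $(a,b)$ by $(a+b-c,c)$. The new terms lie in $[0,z]$, and the first one dominates $a$, $b$ and $c$. Doing this with the first term and each of the others in turn, we make the first term dominate all the rest. By induction, $y=y_1+y_2+\cdots$ with $z\geq y_1\geq y_2\geq\dots\geq0$. Put $x=y_n+y_{2n}+\cdots$.
\end{proof}

Below, $H$ is a finitely generated abelian group, and $|c|$ is the word length of $c\in H$ for some finite generating set.

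\begin{lemma}\label{lem:growth}
Let $\theta\colon H\to G$ be a homomorphism and $F\subseteq H$. Suppose there are $\lambda>0$ and $M$ with $\sigma\theta(c)\geq\lambda|c|-M$ for all $c\in F$ and $\sigma\in\Sigma$. Then, for every $g\in G$, there is $z>0$ such that $\theta(c)>g+|c|z$ for all but finitely many $c\in F$.
\end{lemma}
\begin{proof}
Let $O$ be the open cone of those $x\in H\otimes\R$ with $\sigma\theta(x)>0$ for all $\sigma$. Fix a norm on $H\otimes\R$. For small $\lambda'>0$, all but finitely many elements of $F$ lie in the closed cone
\[
\{x\mid\sigma\theta(x)\geq\lambda'\|x\|\text{ for all }\sigma\in\Sigma\}\subseteq O\cup\{0\}\,.
\]
By compactness, this cone is contained in the cone generated by finitely many $c_j\in H$ that lie in $O$. Passing to multiples, we may assume $\theta(c_j)>u$.

Rounding down, we write each such $c$ as $\sum n_jc_j+c'$, with integers $n_j\geq0$ and $c'$ in a fixed finite set. With $N=\sum n_j$, we get $\theta(c)-g\geq(N-M')u$ and $|c|\leq L(N+1)$, for integers $M'$ and $L$ that do not depend on $c$. Any $z>0$ with $2Lz<u$ will do.
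\end{proof}

\begin{definition}
Let $C$ be a submonoid of $H$, and let $\cT\subseteq\mathrm{Hom}(H,\R)$ be a convex cone of functionals that are non-negative on $C$. A homomorphism $\theta\colon H\to G$ is \emph{admissible} for $(C,\cT)$ if:
\begin{enumerate}[{\rm (i)}]
\item $\theta(c)>0$ for all nonzero $c\in C$;
\item $\sigma\theta$ is an interior point of $\cT$ for all $\sigma\in\Sigma$.
\end{enumerate}
\end{definition}

Since $\Sigma$ is compact, (ii) implies that Lemma~\ref{lem:growth} applies to $F=C$. So if $\theta$ is admissible, there is $z>0$ with
\begin{equation}\label{eq:slack}
\theta(c)>|c|z\quad\text{for all nonzero }c\in C\,.
\end{equation}

\begin{theorem}\label{thm:extension}
Let $(C,\cT)$ and $(C',\cT')$ be pairs as above for $H$ and for $H'=H\oplus\Z e$. Assume that $C'\cap H=C$, that $\cT'$ has nonempty interior, and that restriction maps $\cT'$ onto $\cT$. Then every admissible $\theta\colon H\to G$ has an admissible extension to $H'$.
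\end{theorem}
\begin{proof}
Put $H_n=H\oplus\Z ne$ and $C_n=C'\cap H_n$, and identify $\mathrm{Hom}(H_n,\R)$ with $\mathrm{Hom}(H',\R)$. We first extend $\theta$ to $H_n$ for some power $n$ of $2$, and then halve $n$.

The interior of $\cT'$ maps onto the interior of $\cT$. By compactness, there is $M$ such that, for every $\sigma\in\Sigma$, the open interval
\[
\{t\in(-M,M)\mid(\sigma\theta,t)\text{ is an interior point of }\cT'\}
\]
is nonempty. Its endpoints are continuous functions of $\sigma$; the lower one is convex and the upper one is concave. By Edwards' theorem and density, there are $w\in G$ and $n=2^r$ such that $\sigma(w)/n$ lies in this interval for all $\sigma$. Extend $\theta$ to $H_n$ by $\theta(ne)=w$. By Lemma~\ref{lem:growth}, $\theta(c)>0$ for all but finitely many nonzero $c\in C_n$, and none of the exceptions lies in $H$. Replacing $n$ by a larger power of $2$ and restricting, we obtain an extension that is admissible for $(C_n,\cT')$.

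It remains to show that an admissible extension $\theta$ to $H_{2n}$ yields one to $H_n$. Put $w=\theta(2ne)$. Call $c\in C_n$ \emph{odd} if $c\notin H_{2n}$, and then put $l_c=-\theta(c-ne)$. If $c$ and $c'$ are odd, then $c+c'\in C_{2n}$. This sum is nonzero, because $c$ has infinite order and $\cT'$ has interior points. Therefore
\[
w-l_c-l_{c'}=\theta(c+c')>0\,.
\]

We claim that there are $l\in G$ and $z>0$ with $2l<w$ and $l-l_c>|c|z$ for all odd $c$. This is clear if there are no odd elements. Otherwise, fix one, $c_0$. The set $\{c-ne\mid c\text{ odd}\}$ satisfies the hypothesis of Lemma~\ref{lem:growth}. So there is $z>0$ with $l_{c_0}-l_c>|c|z$ for all odd $c$ outside a finite set $F$ of odd elements, which contains $c_0$. Interpolate twice to find $l'$ and $l$ with
\[
l_c<l'<w-l_{c'}\quad\text{and}\quad l_c<l<l',\ w-l'\qquad(c,c'\in F)\,.
\]
Then $2l<w$, and the claim follows after decreasing $z$.

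By Lemma~\ref{lem:division}, $w-2l=2y+\delta$ with $y\geq0$ and $0\leq\delta\leq z'$, where $z'>0$ is as small as we wish. Define $\theta'\colon H_n\to G$ by $\theta'|_H=\theta|_H$ and $\theta'(ne)=l+y$. For $h\in H$, we have
\begin{align*}
\theta'(c)&=\theta(c)-k\delta&&\text{if }c=h+2kne\,,\\
\theta'(c)&=l-l_c+y-k\delta&&\text{if }c=h+(2k+1)ne\text{ is odd}\,.
\end{align*}
In both cases $|k|$ is at most a constant times $|c|$. By \eqref{eq:slack} and the claim, $\theta'$ is strictly positive on $C_n\setminus\{0\}$ when $z'$ is small. Also, $\sigma\theta'$ is then uniformly close to $\sigma\theta$. Thus $\theta'$ is admissible.
\end{proof}

\section{Amalgamated free products}\label{sec:amalgams}

For a unital C$^*$-algebra, we write $a>0$ if $a$ is positive and invertible. For Cuntz classes, we write $x\leq_s y$ if $x+l[1]\leq y+l[1]$ for some $l$. Classes of projections can be cancelled in this relation. Traces are extended to matrices without normalization, and $d_\tau(a)=\lim\tau(a^{1/n})$. Every tracial state is induced by a homomorphism into a II$_1$ factor: take the free product of its GNS von Neumann algebra with a II$_1$ factor.

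Let $D\subseteq A$ and $D\subseteq B$ be unital inclusions of separable C$^*$-algebras, and let $P=A*_DB$ be the full amalgamated free product. It contains $A$ and $B$. Every matrix over the algebra generated by $A$ and $B$ is a product of rectangular matrices, each of which has its entries in $A$ or in $B$. This is the starting point of Higman's linearization trick.

The next lemma is the dual form of the familiar fact that compatible states extend to $P$ (cf. \cite{boca}). Its use below is modelled on quadratic separation in control theory (\cite{ih}).

\begin{lemma}\label{lem:separation}
Let $\alpha\in M_n(A)$ and $\beta\in M_n(B)$ be self-adjoint, with $\alpha+\beta>0$ in $M_n(P)$. Then there is a self-adjoint $\Pi\in M_n(D)$ with $\alpha+\Pi>0$ and $\beta-\Pi>0$.
\end{lemma}
\begin{proof}
As $M_n(P)=M_n(A)*_{M_n(D)}M_n(B)$, we may take $n=1$. Suppose there is no such $\Pi$. Separating the affine space $\{(\alpha+\Pi,\beta-\Pi)\}$ from the open positive cone of $A\oplus B$, we get states $\varphi$ on $A$ and $\psi$ on $B$ that agree on $D$ and satisfy $\varphi(\alpha)+\psi(\beta)\leq0$.

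In their GNS representations, the cyclic vectors generate equivalent representations of $D$. Add large multiples of the universal representations of $A$ and of $B$, respectively. Since every state of $D$ extends to $A$ and to $B$, the complements of those two cyclic subspaces become equivalent representations of $D$. We obtain a representation of $P$ with a vector that induces both $\varphi$ and $\psi$. This contradicts $\alpha+\beta>0$.
\end{proof}

\begin{proposition}\label{prop:comparison}
Let $e\in M_k(A)$ be a projection and $z\in M_k(A)_+$, with $e\precsim z$ over $P$. Then there are a positive matrix $d$ over $D$ and an integer $j\geq0$ such that
\[
j[1]\leq_s[d]\text{ in }\Cu(B)\quad\text{and}\quad[e]+[d]\leq_s[z]+j[1]\text{ in }\Cu(A)\,.
\]
\end{proposition}
\begin{proof}
There is a matrix $r=r_m\cdots r_1$, with each $r_i$ over $A$ or over $B$, such that $r^*zr+1-e>0$. Assign each index $i$ to $A$ or to $B$ accordingly. Define positive matrices $\alpha$ over $A$ and $\beta$ over $B$ by the following quadratic forms in $\xi=(\xi_0,\dots,\xi_m)$:
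\begin{align*}
\langle\alpha\xi,\xi\rangle&=\langle(1-e)\xi_0,\xi_0\rangle+\langle z\xi_m,\xi_m\rangle+\sum\nolimits_A\|\xi_i-r_i\xi_{i-1}\|^2\,,\\
\langle\beta\xi,\xi\rangle&=\sum\nolimits_B\|\xi_i-r_i\xi_{i-1}\|^2\,.
\end{align*}
Their size is $N=k+N_A+N_B$, where $N_A$ and $N_B$ count the rows of the $r_i$ of each kind. If both forms are small at $\xi$, then $\xi_m$ is close to $r\xi_0$, so $\xi_0$ is small, and hence so is $\xi$. Thus $\alpha+\beta>0$. With $\Pi$ as in Lemma~\ref{lem:separation}, we get
\begin{align*}
N[1]&\leq[\alpha]+[\Pi_+]\leq[1-e]+[z]+N_A[1]+[\Pi_+]&&\text{in }\Cu(A)\,,\\
N[1]&\leq[\beta]+[\Pi_-]\leq N_B[1]+[\Pi_-]&&\text{in }\Cu(B)\,.
\end{align*}
Put $d=\Pi_-$ and $j=k+N_A$. Add $[e]+[d]$ to the first line, and use that $[\Pi_+]+[\Pi_-]\leq N[1]$.
\end{proof}

In the presence of conditional expectations onto $D$, the next statement is part of a known exact sequence (\cite{fg}). We shall not have expectations.

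\begin{proposition}\label{prop:k0}
If $\K_1(D)=0$, then $\K_0(A)\oplus\K_0(B)\to\K_0(P)$ is surjective.
\end{proposition}
\begin{proof}
By Bott periodicity, $\K_0(P)$ is the quotient of $\K_1(C(\mathbb T,P))$ by the classes of constant loops. Every class is represented by an invertible loop $r_m\cdots r_1$, where each $r_i$ is a loop of rectangular matrices over $A$ or over $B$. The square matrix that acts by
\[
(\xi_0,\dots,\xi_{m-1})\mapsto(r_m\xi_{m-1},\ \xi_1-r_1\xi_0,\ \dots,\ \xi_{m-1}-r_{m-1}\xi_{m-2})
\]
differs from $r_m\cdots r_1\oplus1$ by unipotent factors. Each of its columns is over $A$ or over $B$. So we may represent the class by an invertible loop $Z=(X\mid Y)$, with $X$ over $A$ and $Y$ over $B$.

At each point of $\mathbb T$, the range projections of $X$ and $Y$ satisfy $(1-E_X)+(1-E_Y)>0$. Lemma~\ref{lem:separation} gives a self-adjoint $\Pi$ over $D$ with
\[
X^*\Pi X>0\quad\text{and}\quad-Y^*\Pi Y>0\,.
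\]
These conditions are open, and convex in $\Pi$, so we may choose $\Pi$ continuously on $\mathbb T$. They imply that $Z^*\Pi Z$ is invertible, hence so is $\Pi$.

Let $e$ be the positive spectral projection of $\Pi$. For $0\leq t\leq1$, the matrices
\[
eX+t(1-e)X\quad\text{and}\quad(1-e)Y+teY
\]
satisfy the same two inequalities. So they form a path of left invertible matrices. It contains $Z$, and therefore consists of invertible matrices. We may thus assume that $X=eX$ and $Y=(1-e)Y$.

Since $\K_1(D)=0$, after adding identity blocks to $X$ and $Y$ we may multiply $Z$ by a unitary loop over $D$ so that $e$ becomes constant. Then $Z(1)^{-1}Z$ is block diagonal. Its first block is $(X(1)^*X(1))^{-1}X(1)^*X$, which is a loop over $A$. Likewise, its second block is a loop over $B$.
\end{proof}

We also need enough traces. The dilation in the following proof is familiar from the study of finite-dimensional representations of free products (see \cite{el}).

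\begin{lemma}\label{lem:traces}
Let $N$ be a {\rm II}$_1$ factor, embedded diagonally in $M_2(N)$. Let $\lambda\colon P\to N$ be a unital homomorphism that is injective on $A$ and on $B$. Let $g$ be a formal sum of products of elements of $A$ and $B$, let $F\subseteq D$ be finite, and let $\epsilon>0$. Then there is a unitary $U\in M_2(N)$ such that $\|[U,\lambda(d)]\|<\epsilon$ for $d\in F$, and such that the substitution $a\mapsto\lambda(a)$, $b\mapsto U\lambda(b)U^*$ sends $g$ to an element of norm greater than $\|g\|_P-\epsilon$.
\end{lemma}
\begin{proof}
We may assume that $F=F^*$. Choose a separable, simple, infinite-dimensional C$^*$-subalgebra $N_0\subseteq N$ that contains $\lambda(P)$, and an irreducible representation $\sigma$ of $N_0$. Its image contains no nonzero compact operator. Let $\pi$ be a faithful separable representation of $P$ of infinite multiplicity.

By Voiculescu's theorem (\cite{voi}), there are unitaries $V$ and $W$ with $V\pi(a)V^*\approx\sigma\lambda(a)$ and $W\pi(b)W^*\approx\sigma\lambda(b)$, on prescribed finite subsets of $A$ and $B$ and with any prescribed accuracy. So, given $\delta>0$, we can arrange that $U_0=VW^*$ satisfies $\|[U_0,\sigma\lambda(d)]\|<\delta$ for $d\in F$, and that the corresponding substitution sends $g$ to within $\epsilon/2$ of $V\pi(g)V^*$.

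View $U_0$ in the summand $\sigma(N_0)''$ of $N_0^{**}$. By Kaplansky's theorem, it is the $*$-strong limit of a net of contractions $x_i\in N_0$. By the Hahn--Banach theorem, after taking convex combinations we have $\|[x_i,\lambda(d)]\|<\delta$ for $d\in F$. If $\delta$ is small, the unitaries
\[
U_i=\begin{pmatrix}x_i&(1-x_ix_i^*)^{1/2}\\-(1-x_i^*x_i)^{1/2}&x_i^*\end{pmatrix}
\]
commute with $\lambda(F)$ to within $\epsilon$. In the representation $\sigma$ they converge $*$-strongly to $U_0\oplus U_0^*$. As the norm is strongly lower semicontinuous, some $U_i$ will do.
\end{proof}

In particular, if $D=\C$ and both $A$ and $B$ have faithful tracial states, then so does $P$. We now describe the two ways in which relations will be imposed.

\begin{proposition}\label{prop:adjoin}
Let $R$ be a separable unital C$^*$-algebra and $\epsilon>0$. Suppose we are given one of the following:
\begin{enumerate}[{\rm (I)}]
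\item Nonzero projections $p,q\in M_n(R)$ and an element $a\in qM_n(R)p$. A tracial state $\tau$ is called \emph{good} if $\tau(p)=\tau(q)$.
\item An element $y\in M_n(R)_+$ and an integer $m\geq1$. A tracial state $\tau$ is called \emph{good} if $d_\tau(y)+m\leq n$.
\end{enumerate}
Assume that there is a faithful good tracial state, for which the inequality is strict in case {\rm (II)}. Then $R$ embeds unitally in a separable C$^*$-algebra $R'$ that has a faithful tracial state and the following properties.
\begin{enumerate}[{\rm (a)}]
\item In case {\rm (I)}, there is $w\in M_n(R')$ with $w^*w=p$, $ww^*=q$ and $\|a-w|a|\|\leq\epsilon$. In case {\rm (II)}, $m[1]+[(y-\epsilon)_+]\leq n[1]$ in $\Cu(R')$.
\item Good tracial states extend to tracial states on $R'$, and good characters extend to characters.
\item The map $\K_0(R)\to\K_0(R')$ is surjective.
\item Let $z$ be a positive matrix over $R$, with $r[1]\leq_s[z]$ in $\Cu(R')$. Then there is $i\geq0$ such that the following holds in $\Cu(R)$. In case {\rm (I)}, $r[1]+i[p]\leq_s[z]+i[q]$, or the same with $p$ and $q$ interchanged. In case {\rm (II)}, $(r+i(n-m))[1]\leq_s[z]+i[y]$.
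\end{enumerate}
\end{proposition}
\begin{proof}
For $0<t<\epsilon/2$ we define an algebra $P_t$ by adjoining a partial isometry $w$ to a matrix algebra $A$ over $R$.

In case (I), take $R'=R$ if $a$ is invertible from $p$ to $q$. Otherwise, the faithful good trace shows that $|a|$ and $|a^*|$ are not invertible in their corners. Place $p$ and $q$ in orthogonal blocks of $A=M_{2n+1}(R)$. Let $a=v|a|$ be the polar decomposition, and put $a_t=v(|a|-t)_+\in A$. The relations are
\[
w^*w=p\,,\quad ww^*=q\,,\quad w|a_t|=a_t\,.
\]
Let $\Omega\ni0$ be the spectrum of $|a_t|$. Then $P_t=A*_DB$, where $D=C^*(1,p,q,a_t)$ and
\[
D\cong\{f\in C(\Omega,M_2)\mid f(0)\text{ is diagonal}\}\oplus\C\ \subseteq\ B=C(\Omega,M_2)\oplus\C\,.
\]

In case (II), let $A=M_{n+m}(R)$, $q=1_n\oplus0$, $p=0\oplus1_m$ and $y_t=(y-t)_+\in qAq$. The relations are
\[
w^*w=p\,,\quad ww^*\leq q\,,\quad y_tw=0\,.
\]
Let $\Omega\ni0$ be the spectrum of $y_t$. Then $P_t=A*_DB$, where $D=C^*(p,q,y_t)\cong C(\Omega)\oplus\C$ embeds in $B=C(\Omega)\oplus M_2$ by $(f,\mu)\mapsto(f,\mathrm{diag}(f(0),\mu))$.

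In both cases, let $R'$ be the upper left corner of $P_t$, so that $P_t$ is a matrix algebra over $R'$. Property (a) is clear. A good trace gives a homomorphism of $A$ into a II$_1$ factor in which the relations can be solved, and a good character gives one into a matrix algebra with the same property. This proves (b). Since $\Omega\subseteq\R$, we have $\K_1(D)=0$. As $\K_0(D)\to\K_0(B)$ is surjective, (c) follows from Proposition~\ref{prop:k0}.

For (d), Proposition~\ref{prop:comparison} gives $d$ and $j$ with
\begin{equation}\label{eq:d}
r[1_R]+[d]\leq_s[z]+j[1_A]\,,
\end{equation}
such that $d$ has rank at least $jk$ in each $k$-dimensional irreducible representation of $B$. We use the following elementary fact. If a continuous positive matrix function $d$ on a compact subset of $\R$ has rank at least $l$ everywhere, then there is a continuous $\xi$, with $l$ columns, such that $\xi^*d\xi>0$, and any such value of $\xi$ can be prescribed at one point. Indeed, the pointwise solution sets are open and connected, and a solution at a point is also a solution nearby.

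In case (I), choose $\xi(0)$ block diagonal. We get $r_1+r_2=2j$ with
\[
r_1[p]+r_2[q]+j[1-p-q]\leq[d]\quad\text{in }\Cu(D)\,.
\]
Now \eqref{eq:d} gives the assertion, with $i=|r_1-j|$. In case (II), write $d=(d_1,d_2)$ and put $i=\max\{0,j-\rank d_2\}$. Then $d_1$ has rank at least $j$ on $\Omega$, and at least $j+i$ at $0$. Hence $(j+i)[q]\leq[d_1]+i[y_t]$ and $(j-i)[p]\leq[d_2]$, and again \eqref{eq:d} gives the assertion.

It remains to choose $t$ so that $P_t$ has a faithful trace. For $s<t$, the algebra $P_s$ is a quotient of $P_t$. So the norm $\|g\|_t$ of a $*$-polynomial $g$ in $A$ and $w$ increases with $t$. Choose $t$ to be a point of continuity of this function for every $g$ in a countable dense set of polynomials.

Let $s<t$. The faithful good trace gives a homomorphism $\lambda$ from $P_s$ into a II$_1$ factor $N$ that is injective on $A$ and $B$. (In case (II), injectivity on $B$ comes from the strict inequality.) By Lemma~\ref{lem:traces}, there are elements $w'=U\lambda(w)U^*\in M_2(N)$ that satisfy the relations for $s$ as accurately as we wish, and at which $g$ has norm at least $\|g\|_s$, up to an error as small as we wish.

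Such a $w'$ is close to an exact solution of the relations for $t$. In case (I), let $E$ and $E'$ be the spectral projections of $|a|$ and $|a^*|$ for $(t,\infty)$. Then $w'E\approx vE$, and we take $vE$ plus the polar part of $(q-E')w'(p-E)$. In case (II), let $E$ be the spectral projection of $y$ for $(t,\infty)$. Then $Ew'\approx0$, and we take the polar part of $(q-E)w'p$.

Thus the supremum of the norms of $g$ under homomorphisms from $P_t$ to II$_1$ factors is at least $\sup_{s<t}\|g\|_s=\|g\|_t$. These homomorphisms therefore separate $P_t$. Being separable, $P_t$ has a faithful tracial state.
\end{proof}

\section{Existence of algebras with a given completion}\label{sec:existence}

Fix a countable simple Riesz group $G$, a countable abelian group $K$, and $\rho\colon K\to G$. We build the unitization of the algebra we want as an increasing union.

Let $R$ be a unital C$^*$-algebra with a character $\chi$, and put $J=\ker\chi$. Let $b_1,\dots,b_s$ be positive contractions in matrix algebras over $J$, which we call \emph{marked}. Put
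\[
H=\K_0(J)\oplus\Z e_1\oplus\dots\oplus\Z e_s\,.
\]
A \emph{word} is a finite direct sum $b$ of projections over $R$, of elements $b_i$, and of elements $1-b_i$. Then $\chi(b)$ is a projection, whose rank we denote by $r(b)$. The \emph{class} $\cl(b)\in H$ is defined additively by
\[
\cl(p)=[p]-r(p)[1]\,,\qquad\cl(b_i)=e_i\,,\qquad\cl(1-b_i)=-e_i\,.
\]
We say that $b$ is \emph{dominant} if
\[
r(b)[1]\leq_s[(b-\tfrac23)_+]\,.
\]
This condition depends on the projections in $b$ only through the sum of their classes. The classes of the dominant words form a submonoid $C$ of $H$.

A functional $f\in\mathrm{Hom}(H,\R)$ is \emph{compatible} with a tracial state $\tau$ on $R$ if
\[
d_\tau((b-\tfrac23)_+)-r(b)\leq f(\cl(b))\quad\text{for all words }b\,.
\]
This means that $f$ agrees with $\tau$ on $\K_0(J)$, and that each $f(e_i)$ lies between the traces of the spectral projections of $b_i$ for $(\frac23,1]$ and for $[\frac13,1]$. Such functionals are non-negative on $C$. As $\tau$ varies they form a convex set, which contains $0$ (take $\tau=\chi$). Let $\cT$ be the cone generated by this set.

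If $R$ has a faithful tracial state $\tau_0$, then every interior point $f$ of $\cT$ is a positive multiple of a functional compatible with a faithful tracial state. Indeed, take $f_0$ compatible with $\tau_0$, and write $f=\delta f_0+(f-\delta f_0)$ with $\delta>0$ small.

\begin{definition}
A \emph{stage} consists of $R$, $\chi$ and marked elements as above, together with homomorphisms $\kappa\colon\K_0(J)\to K$ and $\theta\colon H\to G$, such that:
\begin{enumerate}[{\rm (i)}]
\item $R$ is separable and has a faithful tracial state;
\item $\K_0(J)$ is finitely generated, and $\theta=\rho\kappa$ on $\K_0(J)$;
\item $\theta$ is admissible for $(C,\cT)$.
\end{enumerate}
An \emph{extension} of a stage is a stage $R'\supseteq R$, with the same unit, whose character, marked elements and homomorphisms extend those of $R$.
\end{definition}

We abbreviate $\theta(\cl(b))$ to $\theta(b)$. The algebra $\C$, with $H=0$, is a stage.

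\begin{lemma}\label{lem:steps}
Each of the following can be achieved in an extension of a given stage.
\begin{enumerate}[{\rm (1)}]
\item A given $k\in K$ lies in the image of $\kappa$.
\item For given $0<g<h$ in $G$, there are marked elements $b,b'$ with $\theta(b)=g$, $\theta(b')=h$ and $[b]\ll[(b'-\frac34)_+]$.
\item A given positive contraction $b\in M_n(J)$, whose spectrum meets $(\frac13,\frac23)$, is marked.
\item A given $c_0\in\ker\kappa$ becomes zero.
\item A given $a\in R$ lies within a given $\epsilon>0$ of an invertible element.
\item A given word $b$ of size $n$, with $\theta(b)<0$, satisfies
\[
(n-r(b))[1]+[(b-\tfrac34)_+]\leq n[1]\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Primes will denote the data of the extension. Except in (3), we shall have a surjection $\hat H\to H'$ and an evident homomorphism $\hat\theta\colon\hat H\to G$, and we shall check:
\begin{enumerate}
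\item[$(*)$] if a nonzero $c\in\hat H$ is mapped into $C'$, then $\hat\theta(c)>0$.
\end{enumerate}
Applied to $\pm c$, this shows that the surjection is injective. So $\kappa'$ and $\theta'$ are well defined, and $\theta'$ satisfies the first condition for admissibility. The second condition will be clear from the lower bound that we give for $\cT'$.

(1). Define $R'$ by $M_2(R')=M_2(R)*_\C\C^2$, and let $p$ be the new projection. There is a retraction $\pi\colon R'\to R$ with $\pi(p)=e_{11}$, and we put $\chi'=\chi\pi$. By Proposition~\ref{prop:k0}, we may take $\hat H=H\oplus\Z$, where the new generator is $\cl(p)$ and is sent to $k$. Lemma~\ref{lem:traces} gives a faithful trace.

Any tracial state of $R$ has an extension that takes a prescribed value in $(0,2)$ at $p$. After rescaling, this gives $\cT'\supseteq\cT\times\R$. If $(c,j)$ is mapped into $C'$, then $j=0$, because $(0,\pm1)\in\cT'$. Applying $\pi$ gives $c\in C$. This proves $(*)$.

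(2). Let $R'=R*_\C C[0,1]$, with new generator $a$. It has a faithful trace by Lemma~\ref{lem:traces}. The retraction $\pi$ given by $\pi(a)=0$ is a homotopy equivalence, and we put $\chi'=\chi\pi$. Mark
\[
b=(3a-2)_+\quad\text{and}\quad b'=\min\{3a,1\}\,,
\]
so that $\hat H=H\oplus\Z^2$, and send their classes to $g$ and $h$. Traces that are concentrated on $\{0,\frac12,1\}$ on $C[0,1]$ show that $\cT'\supseteq\cT\times\{(t,t')\mid0<t<t'\}$. If $(c,j,j')$ is mapped into $C'$, it follows that $j'\geq0$ and $j+j'\geq0$. Applying $\pi$ gives $c\in C$. Since
\[
\hat\theta(c,j,j')=\theta(c)+(j+j')g+j'(h-g)\,,
\]
we obtain $(*)$.

(3). Here $R'=R$ and $H'=H\oplus\Z e$. A word whose class lies in $H$ contains $b$ and $1-b$ equally often. Since $[(b-\frac23)_+]+[(\frac13-b)_+]\leq n[1]$ and $r(b)+r(1-b)=n$, deleting these pairs preserves dominance. Thus $C'\cap H=C$.

Restriction maps $\cT'$ onto $\cT$. For a faithful trace, the compatible values of $f(e)$ fill an interval of positive length, so $\cT'$ has nonempty interior. Now apply Theorem~\ref{thm:extension}.

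(4) and (5). For (4), write $c_0=[p]-[q]$ with nonzero projections $p,q$ over $R$, and let $a=0$. For (5), let $p=q=1$ and $c_0=0$. If $\sigma\in\Sigma$, then $\sigma\theta$ is an interior point of $\cT$ that vanishes at $c_0$. So there is a faithful good trace for Proposition~\ref{prop:adjoin}(I), and $\chi$ is also good. Let $R'$ be the resulting algebra, and let $\hat H=H/\Z c_0$.

By part (b) of that proposition, $\cT'$ contains all $f\in\cT$ with $f(c_0)=0$. By (c), any dominant word over $R'$ can be replaced by a word $b$ over $R$ with the same class. By (d), $\cl(b)+ic_0\in C$ for some $i\in\Z$. This proves $(*)$. For (5), note that $w|a|$ is a limit of invertible elements.

(6). Put $y=(b-\frac23)_+$ and $m=n-r(b)$. We may assume that $m\geq1$. If $f$ is compatible with $\tau$ and $f(\cl(b))<0$, then $d_\tau(y)+m<n$. So the hypothesis of Proposition~\ref{prop:adjoin}(II) holds, and $\chi$ is good. Apply that proposition with $\epsilon=\frac1{12}$, and let $\hat H=H$.

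Then $\cT'$ contains all $f\in\cT$ with $f(\cl(b))<0$. If $c\in H$ is mapped into $C'$, parts (c) and (d) give $c+i\,\cl(b)\in C$ for some $i\geq0$. Since $\theta(b)<0$, this proves $(*)$.
\end{proof}

\begin{theorem}\label{thm:existence}
There is a separable, simple, non-elementary C$^*$-algebra $A$ of stable rank one with
\[
\Cu(A)\cong S(G,K,\rho)\quad\text{and}\quad\K_0(A)\cong K\,.
\]
\end{theorem}
\begin{proof}
Starting from $\C$, build a sequence of extensions in which each of the following tasks of Lemma~\ref{lem:steps} is eventually carried out. We take all tasks (1) and (2), and all tasks (4) that arise at some stage. For every stage, we take (5) for a countable dense set of elements and all rational $\epsilon$, and (6) for the words formed with a countable dense set of projections. We also take (3), whenever it applies, for $b=f_\delta(a)$. Here $a$ runs through a countable dense set of positive matrices over $J$, the number $\delta>0$ is rational, and $f_\delta$ is $0$ on $[0,2\delta]$, is $1$ on $[3\delta,\infty)$ and is linear in between. Each stage contributes countably many tasks, so they can all be scheduled.

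Let $R_\infty$ be the limit, and let $A$ be the kernel of its character. By (5), $R_\infty$ and $A$ have stable rank one. By (1) and (4), $\kappa$ identifies $\K_0(A)$ with $K$. A word that is dominant over $R_\infty$ is dominant at some stage. So its class is either zero or has strictly positive image in $G$.

We first identify $\V(A)$. A nonzero projection over $A$ is dominant, since $r(p)=0$. Its class is nonzero, because all stages have faithful traces. So it belongs to $K^{++}$. Conversely, let $k\in K^{++}$, and write $-k=\cl(p)$. By (6) and cancellation, $[p]\leq r(p)[1]$. The complementary projection has class $k$ and is annihilated by $\chi$, so it is a projection over $A$. Thus $\V(A)=\{0\}\cup K^{++}$.

Let $\cM$ be the monoid of finite direct sums $b$ of marked elements and of projections over $A$. Put $b^-=[(b-\frac34)_+]$ and $b^+=[b]$. We check the conditions of Proposition~\ref{prop:recognition}. Condition (e) is clear, and (d) is task (2). Let $b,b'\in\cM$ have sizes $n$ and $n'$.

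(a). If $[b]\leq[(b'-\frac34)_+]$, then
\[
n[1]\leq[(\tfrac13-b)_+]+[b]\leq[(\tfrac13-b)_+]+[(b'-\tfrac23)_+]\,.
\]
So the word $(1-b)\oplus b'$ is dominant, and $\theta(b)\leq\theta(b')$.

(b). If $\theta(b)<\theta(b')$, task (6) for the word $b\oplus(1-b')$ gives
\[
n[1]+[(b-\tfrac34)_+]+[(\tfrac14-b')_+]\leq(n+n')[1]\,.
\]
Add $[b']$ to both sides, and use that $n'[1]\leq[(\frac14-b')_+]+[b']$. Cancelling $(n+n')[1]$, we get $[(b-\frac34)_+]\leq[b']$.

(c). If $0\neq x'\ll x$, there are $a$ and $\delta$ as above with $x'\leq[(a-3\delta)_+]$ and $[(a-2\delta)_+]\leq x$. Either $f_\delta(a)$ is marked, or its spectral projection for $(\frac12,1]$ lies over $A$. In both cases we get $b\in\cM$ with $x'\leq b^-$ and $b^+\leq x$. The word $b$ is dominant and has nonzero class, so $\theta(b)>0$.

Therefore $\Cu(A)\cong S(G,K,\rho)$. In this monoid, the multiples of any nonzero element have the largest element $G$ as their supremum, and there is no minimal nonzero element. Hence $A$ is simple and non-elementary.
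\end{proof}

This completes the proof of the theorem in the Introduction. The implication (i) $\Rightarrow$ (ii) follows from Section~\ref{sec:prelim} and Theorem~\ref{thm:thin}. The implication (ii) $\Rightarrow$ (iii) is Theorem~\ref{thm:structure}, and (iii) $\Rightarrow$ (i) is Theorem~\ref{thm:existence}.

\section{Some applications}\label{sec:applications}

We begin with the Cuntz semigroup in its classical form. Let $\Lambda_b(G)$ be the set of open intervals that are bounded above.

\begin{corollary}
The pairs $(\W(A),[1])$, for $A$ unital, separable, simple, infinite-dimensional and of stable rank one, are up to isomorphism exactly the pairs
\[
(\{0\}\sqcup K^{++}\sqcup\Lambda_b(G),\,k)\,,
\]
where $G$ is a countable simple Riesz group, $\rho\colon K\to G$ is a homomorphism from a countable abelian group, and $k\in K^{++}$.
\end{corollary}
\begin{proof}
By \cite[Section 2]{abp}, $\W(A)$ is hereditary in $\Cu(A)$. So it consists of the elements below a multiple of $[1]$, and in $S(G,K,\rho)$ these form the monoid displayed. For the converse, take the corner of class $k$ in the stabilization of the algebra given by Theorem~\ref{thm:existence}.
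\end{proof}

Strict comparison can fail in stable rank one, but almost divisibility cannot.

\begin{corollary}
Let $A$ be a separable, simple, non-elementary C$^*$-algebra of stable rank one. If $x'\ll x$ in $\Cu(A)$ and $n\geq1$, there is $y$ with $ny\leq x$ and $x'\leq(n+1)y$.
\end{corollary}
\begin{proof}
We work in $S(G,K,\rho)$, and assume that $x\neq0$. There is $g>0$ such that $\hat g\leq x$ and $x'\leq\hat h$ for all $h>g$. Indeed, take $g=\rho(x)$ if $x$ is compact, and a sufficiently large $g\in x$ otherwise.

Choose $z_0,z>0$ with $nz_0<g$ and $nz<z_0$. Apply Lemma~\ref{lem:division} to $g-nz_0$ and $z$, and add $z_0$ to the element obtained. We get $h\geq z_0$ with $nh\leq g\leq nh+(n-1)z<(n+1)h$. Put $y=\hat h$.
\end{proof}

Our last application shows that the non-compact part of the Cuntz semigroup says nothing about the supply of projections. Its proof includes the simple, cancellative case of the realization question for algebras of real rank zero discussed in \cite{abcpv}.

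\begin{corollary}
Let $A$ be a separable, simple, non-elementary C$^*$-algebra of stable rank one. There are two further such algebras, $A_0$ and $A_1$, with $A_0$ stably projectionless and $A_1$ of real rank zero, such that the non-compact elements of $\Cu(A)$, $\Cu(A_0)$ and $\Cu(A_1)$ form isomorphic ordered semigroups.
\end{corollary}
\begin{proof}
Write $\Cu(A)\cong S(G,K,\rho)$, and apply Theorem~\ref{thm:existence} to $(G,0,0)$ and to $(G,G,\mathrm{id})$. The non-compact part is $\Lambda(G)$ in all three cases. The first algebra has $\V(A_0)=0$. The second has $\V(A_1)=G^+$, and every element of $\Cu(A_1)$ is the supremum of an increasing sequence of compact elements. So $A_1$ has real rank zero, by \cite{cei}.
\end{proof}

\begin{remark}
{\rm Three questions are left open. We do not know which of the monoids $S(G,K,\rho)$ come from nuclear algebras, nor what the range is in the non-simple case. We also do not know whether the density of thin elements follows from the other axioms in condition (ii) of the main theorem.}
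\end{remark}

\end{document}
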